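\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\curl}{\operatorname{curl}}

\begin{document}

\title[Unreachable configurations]{Conjugate points and unreachable configurations of a three-dimensional ideal fluid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the two-point problem for the three-dimensional Euler equations can have no solution in the Sobolev class of its data. The exponential map of the group of axisymmetric volume-preserving diffeomorphisms of a ball, a solid torus or a sphere is not onto the identity component. On a convex body with two conical tips there is a configuration, isotopic to the identity, which no Euler flow of that class reaches, with or without symmetry. Both results come from one mechanism, which has the following form on any closed three-manifold: the geodesics that have passed a non-Fredholm conjugate point form an open set, but their endpoints form a meagre set. We also determine exactly where the exponential map is Fredholm.
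\end{abstract}

\maketitle

\section*{Introduction}

By Arnold's theorem \cite{Arn}, the motions of an ideal fluid are the geodesics of the kinetic energy metric on the group of volume-preserving diffeomorphisms. One of the first things to ask about a Riemannian manifold is whether any two of its points are joined by a geodesic. For a fluid this asks whether every rearrangement of the particles that can be produced by stirring is also produced by a free motion with a suitable initial velocity. In this paper we find an obstruction to this in dimension three and use it to construct counterexamples.

\medskip

Let $M$ be a compact Riemannian three-manifold, let $s>5/2$, and let $\D^s_\mu(M)$ be the group of its volume-preserving diffeomorphisms of Sobolev class $H^s$. If $u$ solves the Euler equations
$$
\partial_tu+\nabla_uu=-\nabla p,\qquad \operatorname{div}u=0,\qquad u(0)=u_0
$$
for $0\le t\le1$ and $\eta(t)$ is its flow, one sets $\exp_e u_0=\eta(1)$. Ebin and Marsden \cite{EM} proved that $\exp_e$ is a smooth map on an open subset of $T_e\D^s_\mu(M)$ and that it covers a neighbourhood of the identity $e$.

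Whether $\exp_e$ covers the whole identity component is known as the surjectivity problem, or the weak hydrodynamical Hopf--Rinow problem; see \cite{DHM}, and \cite{KMS} for surfaces. Shnirelman \cite{Sh} constructed configurations of the three-dimensional cube which cannot be reached by a \emph{shortest} path. His theorem does not exclude geodesics that are not minimizing.

Khesin and Misio\l ek \cite{KM} related the shocks of the Burgers equation to focal points of $\D^s_\mu(M)$ in the full diffeomorphism group. They also pointed to the link between covering properties of an exponential map and its epi-conjugate points, where its differential is not onto. In three-dimensional hydrodynamics such points abound. Ebin, Misio\l ek and Preston \cite{EMP} showed that $d\exp_e$, which is Fredholm for closed surfaces, need not be Fredholm in dimension three. Preston \cite{P1,P2} found whole intervals of conjugate points by means of an ordinary differential equation along particle paths. In the opposite direction, Lichtenfelz, Misio\l ek and Preston \cite{LMP} proved the Fredholm property on the axisymmetric subgroup for small swirl. These results concern the differential of $\exp_e$, whereas we are interested in its image. We prove the following.

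\smallskip

$i)$ Call a geodesic \emph{supercritical} if the action of some particle can be decreased by varying its path inside a plane carried by the flow. The endpoint of such a geodesic has a gap in its high-frequency spectrum. Consequently, for closed $M$, the supercritical initial velocities form an open set whose image under $\exp_e$ is meagre (Theorems \ref{thm:rough} and \ref{thm:meagre}).

$ii)$ For closed $M$, the operator $d\exp_e(u_0)$ is Fredholm if and only if all these planar second variations are positive (Theorem \ref{thm:fred}). Thus a generic configuration is not reached by any geodesic that has passed a non-Fredholm point.

$iii)$ If $M$ has a rotation axis, the exponential map of the group of axisymmetric diffeomorphisms is not onto its identity component. Every smooth configuration whose twist along the axis exceeds $2\pi$ is a limit of omitted ones (Theorem \ref{thm:axi}).

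$iv)$ There are a convex body in $\R^3$, smooth except at two points, and a volume-preserving $H^s$ diffeomorphism of it, joined to $e$ by a path of finite length, which is not the endpoint of any $H^s$ Euler flow. No symmetry, minimality or energy bound is assumed of the flow (Theorem \ref{thm:cone}).

\smallskip

In $iii)$ and $iv)$ topology forces every candidate flow to be supercritical, and $i)$ then excludes them all. Two limitations should be stated. We do not settle surjectivity for the full group of a smooth manifold, where the question is now reduced to the non-supercritical geodesics in the sense of $i)$. Also, the omitted diffeomorphisms that we construct have finite smoothness, although they may be taken smoother than $H^s$ by a fixed fraction of a derivative.

Sections \ref{sec:planes} and \ref{sec:freq} contain the finite-dimensional and the analytic preparations. The four sections after them treat $i)$--$iv)$ in turn.

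\section{Material planes}\label{sec:planes}

Unless stated otherwise, $M$ is either a compact oriented Riemannian three-manifold, possibly with boundary, or a convex body in $\R^3$. We embed it isometrically in some $\R^N$. An \emph{Euler flow} is a curve $\eta\in C^1([0,1];H^s)$ of volume-preserving diffeomorphisms of $M$, with $\eta(0)=e$, whose velocity field solves the Euler equations. Around interior points we always use \emph{volume charts}, in which $\mu=dx$. (If $\mu=m\,dx$, replace $x_3$ by $\int_0^{x_3}m\,dx_3$.) In such a chart put
$$
A=D\eta(t,x):\R^3\to\R^N,\qquad \Lambda=A^TA,\qquad \Omega=A^T\dot A-\dot A^TA .
$$
Thus $\Lambda$ is the pull-back of the metric and the skew matrix $\Omega$ represents the pull-back of the vorticity two-form. Incompressibility and the Kelvin--Helmholtz theorem say that
\begin{equation}\label{cauchy}
\det\Lambda=1,\qquad \Omega=\Omega(x)\ \text{ does not depend on }t .
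\end{equation}

For a unit vector $\nu\in\R^3$ let $\pi_\nu$ be the orthogonal projection onto $\nu^\perp$. Consider the quadratic form
\begin{equation}\label{index}
I_{x,\nu}(y)=\int_0^1\big(\langle\Lambda\dot y,\dot y\rangle+\langle\Omega y,\dot y\rangle\big)\,dt,
\qquad y\in H^1_0([0,1];\nu^\perp),
\end{equation}
which depends only on the plane $\nu^\perp\subset T_xM$ and not on the chart. Let $\lambda(x,\nu)$ be its minimum under the constraint $\int|y|^2dt=1$. This is a continuous function of $(x,\nu)$.

\begin{defn}
An Euler flow is \emph{supercritical at} $x$ if $\lambda(x,\nu)<0$ for some $\nu$, and \emph{supercritical} if this holds at some $x$. It is \emph{subcritical} if $\lambda(x,\nu)>0$ for all $x$ and $\nu$.
\end{defn}

The Euler--Lagrange equation of \eqref{index}, integrated once, is
\begin{equation}\label{model}
\pi_\nu(\Lambda\dot y+\Omega y)=c,\qquad y(t)\in\nu^\perp,\qquad y(0)=0,
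\end{equation}
with a constant $c\in\nu^\perp$. This is the equation obtained by Preston \cite{P2} from the WKB method of \cite{FV,LH}. We define $\Phi(x,\nu):\nu^\perp\to\nu^\perp$ by $\Phi(x,\nu)c=y(1)$. It is continuous in $(x,\nu)$ and smooth in $\nu$.

\begin{lem}\label{lem:planes}
Fix $x$, and let $d(\nu)$ be the least singular value of $\Phi(x,\nu)$.

{\rm(a)} One has $d(\nu)>0$ for all $\nu$ if and only if $\lambda(x,\nu)>0$ for all $\nu$.

{\rm(b)} If the flow is supercritical at $x$, there is $c_0>0$ such that for all small $\delta>0$ the set
$$
Z_\delta=\{\nu\in S^2:\ d(\nu)\le\delta,\ |\nu\times e_3|\ge c_0\}
$$
has area at least $c_0\delta$.
\end{lem}

\begin{proof}
If $\Phi c=0$ with $c\ne0$, the solution of \eqref{model} is nonzero and $I_{x,\nu}(y)=\int\langle c,\dot y\rangle\,dt=0$, so $\lambda\le0$. If $\lambda=0$, a minimizer solves \eqref{model} with $c\neq0$, so $d=0$. Write $\Omega y=\omega\times y$ and choose $\nu_+\perp\omega$. The second term in \eqref{index} vanishes on the plane $\nu_+^\perp$, hence $\lambda(x,\pm\nu_+)>0$. Now (a) follows from the intermediate value theorem.

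For (b), consider the meridians from $\nu_+$ to $-\nu_+$. There is a closed interval of longitudes, of positive length, whose meridians meet the open set $\{\lambda<0\}$ and do not contain $\pm e_3$ as interior points. Each of them contains a zero of $\lambda$, and hence of $d$, at a distance from $\pm\nu_+$ which is bounded below. Since $d$ is Lipschitz, $d\le\delta$ on an arc of length comparable to $\delta$ around this zero. Fubini's theorem gives the claim.
\end{proof}

\begin{lem}\label{lem:rot}
Suppose that $D\eta(t,x)$ maps a plane $\Pi\subset T_xM$ onto its parallel translate along the path $\eta(t,x)$, and that in a parallel orthonormal frame it acts on $\Pi\cong\mathbb C$ as multiplication by $\rho(t)e^{i\Theta(t)}$, with $\rho>0$ and $\Theta(0)=0$. If $|\Theta(1)|>\pi$, the flow is supercritical at $x$.
\end{lem}

\begin{proof}
As bilinear forms on $\Pi$, $\Lambda$ and $\Omega$ correspond to multiplication by $\rho^2$ and $2i\rho^2\dot\Theta$. By \eqref{cauchy}, $k=\rho^2\dot\Theta$ is a nonzero constant. Put $\Theta_1=\Theta(1)$, $f=\sin(\pi\Theta/\Theta_1)$ and $y=fe^{-i\Theta}$. Then \eqref{index} equals
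\[
\int_0^1\rho^2(\dot f^2-\dot\Theta^2f^2)\,dt=\frac{k\Theta_1}{2}\Big(\frac{\pi^2}{\Theta_1^2}-1\Big)<0 .\qedhere
\]
\end{proof}

\begin{exmp}\label{ex:super}
A rotation of $S^3$ about a great circle through an angle greater than $\pi$ is supercritical. So is a steady circular planar vortex on the flat torus $\mathbb T^3$ whose core turns through such an angle.
\end{exmp}

\begin{rem}\label{rem:action}
For a smooth flow, an integration by parts turns \eqref{index} into
$$
\int_0^1\Big(|\nabla_tY|^2-\langle R(Y,\dot\eta)\dot\eta,Y\rangle-\nabla^2p(Y,Y)\Big)dt,
\qquad Y=D\eta\,y .
$$
This is the second variation of the action of one particle in the potential $p$. Its last term is the density of the shape operator of \cite{KM} in the normal direction $\nabla p$.
\end{rem}

\section{High frequencies of a geodesic}\label{sec:freq}

We now show that \eqref{model} governs the high frequencies of the flow $\eta$ itself, and not only those of its infinitesimal perturbations. Put $\sigma=s-1$ and fix
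$$
0<\alpha<\min(1,s-5/2),
$$
so that $H^\sigma(\R^3)\subset C^\alpha$. Norms without a subscript are $L^2$ norms. Let $\theta$ be a smooth radial function equal to $1$ for $|\xi|\le3/4$ and to $0$ for $|\xi|\ge1$. Let $\Delta_j$ be the Fourier multiplier with symbol $\theta(2^{-j-1}\xi)-\theta(2^{-j}\xi)$. This symbol equals $1$ on the shell
$$
\Sigma_j=\{2^j\le|\xi|\le\tfrac32\,2^j\}.
$$
Throughout, $j$ is large and $\nu=\xi/|\xi|$.

\begin{lem}\label{lem:bony}
If $G$ is smooth, $G(0)=0$, and $V$ ranges over a bounded subset of $H^\sigma(\R^3;\R^m)$, then
$$
\|\Delta_jG(V)-G'(V)\Delta_jV\|\le C2^{-j(\sigma+\alpha)} .
$$
\end{lem}

\begin{proof}
Let $a=G'(V)\in C^\alpha$ and $a_k=\theta(2^{3-k}D)a$. The paralinearization theorem of Bony and Meyer \cite{B,Me} states that $G(V)-\sum_{k\ge0}a_k\Delta_kV$ is bounded in $H^{\sigma+\alpha}$. Only the terms with $|k-j|\le3$ survive the application of $\Delta_j$. Both $\|a-a_k\|_{L^\infty}$ for these $k$ and the $L^2$ operator norm of $[\Delta_j,a]$ are $O(2^{-j\alpha})$. Since $\|\Delta_kV\|\le C2^{-k\sigma}$, the lemma follows.
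\end{proof}

Let $\mathsf n(q)$ be the orthogonal projection onto the normal space of $M\subset\R^N$ at $q$, extended smoothly to all $q\in\R^N$. For $N\times3$ matrices $A,B$ put
$$
F(q,A,B)=\big(\mathsf n(q)A,\ \det A^TA,\ A^TB-B^TA\big).
$$
By \eqref{cauchy}, an Euler flow satisfies
\begin{equation}\label{system}
F(\eta,D\eta,D\dot\eta)=(0,1,\Omega).
\end{equation}
Fix $x$. The derivative of $F$ in $(A,B)$, taken at $(\eta,D\eta,D\dot\eta)(t,x)$ and applied to $(w\nu^T,\dot w\nu^T)$, is
$$
L_{x,\nu}w=\big(\mathsf nw\nu^T,\ 2\nu\cdot\Lambda^{-1}A^Tw,\ \zeta\nu^T-\nu\zeta^T\big),
\qquad \zeta=A^T\dot w-\dot A^Tw .
$$
Real linear maps are extended complex linearly.

\begin{lem}\label{lem:ode}
Let $w\in C^1([0,1];\mathbb C^N)$ satisfy $L_{x,\nu}w=(0,0,b)+f(t)$, where $b$ is a constant skew-symmetric matrix. Put
$R=|w(0)|+|f(0)|+|f(1)|+\int_0^1|f|\,dt$. Then
$$
|w(1)-A(1,x)\Phi(x,\nu)b\nu|\le CR,\qquad |b|\le C(|b\nu|+R),
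$$
uniformly in $\nu$ and locally uniformly in $x$.
\end{lem}

\begin{proof}
Put $c=b\nu$. The third component of the equation, applied to $\nu$, gives $\pi_\nu\zeta=c+O(|f|)$. The matrix $\zeta\nu^T-\nu\zeta^T$ depends only on $\pi_\nu\zeta$, so the second inequality follows on setting $t=0$.

Let $z=\pi_\nu A^Tw$ and define $y\in\nu^\perp$ by $\pi_\nu\Lambda y=z$. The linear map
$$
w\mapsto(\mathsf nw,\ \nu\cdot\Lambda^{-1}A^Tw,\ \pi_\nu A^Tw)
$$
is injective, because a vector in its kernel has the form $Ay'$ with $y'\in\nu^\perp$ and $\pi_\nu\Lambda y'=0$. It takes $w-Ay$ to $O(|f|)$, hence $|w-Ay|\le C|f|$ at each time. Since $2\dot A^TA=\dot\Lambda-\Omega$, we obtain
$$
\dot z=\pi_\nu\zeta+2\pi_\nu\dot A^Tw=c+\pi_\nu(\dot\Lambda-\Omega)y+O(|f|).
$$
Without the error term this is \eqref{model}, written as a linear equation for $z$. As $|z(0)|\le C|w(0)|$, Gronwall's inequality gives $|y(1)-\Phi c|\le CR$, which proves the first inequality.
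\end{proof}

Take a volume chart $U$ centred at an interior point $0$, and concentric balls $U_1\Subset U_2\Subset U_3\Subset U$. Fix $\chi_0\in C_c^\infty(U)$ equal to $1$ near $\overline U_3$, and write $\tilde f=\chi_0f$. Choose $\chi\in C_c^\infty(\R^3)$ equal to $1$ near $0$ with $\sum_{k\in\mathbb Z^3}\chi(\cdot-k)^2=1$, and put
$$
\chi_{j,x}=\chi\big(2^{j/2}(\cdot-x)\big),\qquad x\in X_j=2^{-j/2}\mathbb Z^3\cap U_2 .
$$
The supports of these functions lie in $U_3$ and have bounded overlap, and $\sum_x\chi_{j,x}^2=1$ on $U_1$.

We treat two cases together. In the first, $W=\eta$ and $\Omega_W=\Omega$. In the second, $M$ is closed and $W$ is the Jacobi field
$$
J(t)=d\exp_e(tu_0)\,tv,\qquad \|v\|_{H^s}\le1,
$$
regarded as a map to $\R^N$. By \cite{EM} it is bounded in $C^1([0,1];H^s)$ uniformly in $v$. In this case $\Omega_W$ is the vorticity matrix $\Omega_v=(\partial_kv^\flat_i-\partial_iv^\flat_k)_{ik}$. In both cases set
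$$
w_{j,x}(t,\xi)=i|\xi|\,\big(\chi_{j,x}\Delta_j\tilde W(t)\big)^\wedge(\xi),\qquad
b_{j,x}(\xi)=\big(\chi_{j,x}\Delta_j\tilde\Omega_W\big)^\wedge(\xi).
$$

\begin{prop}\label{prop:freq}
There are functions $R_{j,x}(\xi)$ such that
\begin{gather*}
|w_{j,x}(1)-A(1,x)\Phi(x,\nu)b_{j,x}\nu|\le R_{j,x},\qquad |b_{j,x}|\le C|b_{j,x}\nu|+R_{j,x},\\
\sum_{x\in X_j}\|R_{j,x}\|^2\le2^{-2j\sigma}\varepsilon_j^2 .
\end{gather*}
For $W=\eta$ one can take $\varepsilon_j=C2^{-j\alpha/2}$. For $W=J$ the sequence $\varepsilon_j$ is square summable and independent of $v$.
\end{prop}

\begin{proof}
Let $V_W=(\tilde W,D\tilde W,D\partial_t\tilde W)$ and $V=V_\eta$. These are bounded in $H^\sigma(\R^3)$ uniformly in $t$. We claim that
\begin{equation}\label{block}
\big\|F'(V)\Delta_jV_W-(0,0,\Delta_j\tilde\Omega_W)\big\|_{L^2(U_3)}\le C2^{-j\sigma}\big(2^{-j\alpha}+\gamma_j(t)\big),
\end{equation}
where $\gamma_j=0$ for $W=\eta$ and $\gamma_j(t)=2^{j\sigma}\|\Delta_jV(t)\|$ for $W=J$.

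Indeed, by \eqref{system} the function $F(V)-(0,\chi_0,\tilde\Omega)$ vanishes near $\overline U_3$. Its image under $\Delta_j$ therefore decays in $L^2(U_3)$ faster than any power of $2^{-j}$, and so does $\Delta_j\chi_0$. Lemma \ref{lem:bony} gives \eqref{block} for $W=\eta$. Differentiating \eqref{system} with respect to $u_0$ shows that $F'(V)V_J=(0,0,\tilde\Omega_v)$ near $\overline U_3$. We apply Lemma \ref{lem:bony} to $G(V,V_J)=F'(V)V_J$. The additional term $F''(V)(\Delta_jV,V_J)$ has norm at most $C\|\Delta_jV\|$, which proves \eqref{block} for $W=J$.

Now freeze the coefficients at $x$. The residual $L_{x,\nu}w_{j,x}-(0,0,b_{j,x})$ is the Fourier transform of
$$
F'_{A,B}(V(t,x))\big(D(\chi_{j,x}\Delta_j\tilde W),\,D(\chi_{j,x}\Delta_j\partial_t\tilde W)\big)
-(0,0,\chi_{j,x}\Delta_j\tilde\Omega_W).
$$
This function is supported in $\operatorname{supp}\chi_{j,x}$, where $F'(V)$ differs from its value at $x$ by $O(2^{-j\alpha/2})$. There it is bounded pointwise by
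\begin{multline*}
\big|F'(V)\Delta_jV_W-(0,0,\Delta_j\tilde\Omega_W)\big|+C2^{-j\alpha/2}|\Delta_jV_W|\\
+C2^{j/2}\big(|\Delta_j\tilde W|+|\Delta_j\partial_t\tilde W|\big).
\end{multline*}
The last term accounts for the derivatives of $\chi_{j,x}$ and for the derivative of $F$ in $q$, and its norm is $O(2^{-j\sigma-j/2})$. This majorant does not depend on $x$. By bounded overlap and Plancherel's theorem, the squared norms of the residuals at time $t$ add up to at most $C2^{-2j\sigma}(2^{-j\alpha/2}+\gamma_j(t))^2$. The sum $\sum_x\|w_{j,x}(0)\|^2$ decays faster than any power of $2^{-j}$, since $\eta(0)$ is smooth and $J(0)=0$.

Lemma \ref{lem:ode}, applied for each $\xi\ne0$, and Minkowski's inequality give the proposition with
$$
\varepsilon_j=C\Big(2^{-j\alpha/2}+\gamma_j(0)+\gamma_j(1)+\int_0^1\gamma_j\,dt\Big).
$$
This is square summable because $\sum_j\gamma_j(t)^2\le C\|V(t)\|^2_{H^\sigma}$.
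\end{proof}

For a map $g:U\to\R^N$ define its normalized $j$-th block at the centre of the chart by
$$
B_jg=2^{js}\big(\chi_{j,0}\Delta_j\tilde g\big)^\wedge .
$$
Taking $x=0$ and $c_j=2^{js}b_{j,0}\nu/(i|\xi|)$ in Proposition \ref{prop:freq}, we get
\begin{equation}\label{constraint}
\big\|B_jW(1)-A(1,0)\Phi(0,\nu)c_j\big\|_{L^2(\Sigma_j)}\le\varepsilon_j,\qquad \|c_j\|_{L^2(\Sigma_j)}\le C .
\end{equation}

\section{Endpoints of supercritical geodesics}

By \eqref{constraint}, one polarization is almost absent from $B_j\eta(1)$ near the directions in which $\Phi$ is singular. These directions depend on the unknown flow, so we need a profile that contains every real polarization in almost every direction. Let $\varphi\ge0$ be a nonzero smooth radial function supported in the unit ball, and put
$$
\psi=\curl(\varphi e_3)+\curl\curl(\varphi e_3).
$$
This field is divergence-free and invariant under rotations about the $x_3$-axis. We have $\hat\psi=\hat\varphi\,\big(i\xi\times e_3-\xi\times(\xi\times e_3)\big)$, and $\hat\varphi>0$ on $\Sigma_0$ because $3/2<\pi/2$. The real and imaginary parts of $\hat\psi$ are orthogonal vectors in $\xi^\perp$. Hence
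\begin{equation}\label{polar}
|\ell\cdot\hat\psi(\xi)|\ge c\,|\nu\times e_3|\quad\text{for $\xi\in\Sigma_0$ and every real unit vector $\ell\perp\xi$}.
\end{equation}
Put $\psi_j=2^{3j/2}\psi(2^j\cdot)$ and fix $0<\beta<\alpha/4$.

\begin{defn}
Let $x_0$ be an interior point, with a chart centred at it as in Section \ref{sec:freq}. Let $\mathcal O_j(x_0)$ be the $C^1$-open set of diffeomorphisms $g$ with
$$
\big\|B_jg-2^{-j\beta}Dg(0)\widehat{\psi_j}\big\|_{L^2(\Sigma_j)}<2^{-j\alpha/2}.
$$
We call $g$ \emph{rough at} $x_0$ if it lies in $\mathcal O_j(x_0)$ for infinitely many $j$.
\end{defn}

\begin{thm}\label{thm:rough}
If $g$ is rough at $x_0$, then no Euler flow ending at $g$ is supercritical at $x_0$.
\end{thm}

\begin{proof}
Suppose that there is such a flow. Let $g\in\mathcal O_j(x_0)$ and put $\delta=2^{-j\alpha/2}$. Since $Dg(0)=A(1,0)$ is injective, \eqref{constraint} gives
$$
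2^{-j\beta}\widehat{\psi_j}=\Phi(0,\nu)c_j+f_j\ \text{ on }\Sigma_j,\qquad \|f_j\|_{L^2(\Sigma_j)}\le C\delta .
$$
Let $\xi\in\Sigma_j$ have its direction in the set $Z_\delta$ of Lemma \ref{lem:planes}. There is a real unit vector $\ell\perp\xi$ with $|\Phi^T\ell|\le\delta$. Pairing with $\ell$ and using \eqref{polar}, we find
$$
c\,2^{-j\beta}2^{-3j/2}\le\delta|c_j(\xi)|+|f_j(\xi)| .
$$
These $\xi$ fill a volume of at least $c\,\delta\,2^{3j}$. Squaring and integrating yields $2^{-2j\beta}\delta\le C\delta^2$, that is, $2^{-2j\beta}\le C2^{-j\alpha/2}$. Since $\beta<\alpha/4$, this fails for large $j$.
\end{proof}

From now on $r$ is any number with
\begin{equation}\label{r}
s\le r<s+\tfrac14\min(1,s-5/2),
\end{equation}
and $\alpha,\beta$ are chosen so that $r<s+\beta$. Let $h_j^\tau$, $0\le\tau\le1$, be the flow of the field $2^{-j(s+\beta)}\psi_j$ in the chart at $x_0$, extended by the identity. These are smooth volume-preserving diffeomorphisms of $M$.

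\begin{prop}\label{prop:bump}
Let $g_0$ be a smooth volume-preserving diffeomorphism.

{\rm(a)} The $H^r$-length of the path $g_0\circ h_j^\tau$ tends to zero as $j\to\infty$, and $g_0\circ h_j^1\in\mathcal O_j(x_0)$ for all large $j$.

{\rm(b)} Let $P$ be a countable set of interior points, each with a chart. There is a path in $\D^r_\mu(M)$, of arbitrarily small $H^r$-length, from $g_0$ to a diffeomorphism $g$ which is rough at every point of $P$. It consists of a sequence of paths as in {\rm(a)}, centred at points of $P$, and their limit point $g$. In particular $g=g_0$ and $Dg=Dg_0$ on $\partial M$.
\end{prop}

\begin{proof}
Let $H^\tau$ be the flow of $\psi$ and put $\epsilon=2^{-j(s+\beta-5/2)}\le2^{-j\alpha}$. Then $h_j^\tau(x)=2^{-j}H^{\epsilon\tau}(2^jx)$. The velocity of the path in (a) has the form $2^{-j}\epsilon E(2^jx)$, where $E$ is supported in the unit ball and bounded in every $C^k$, uniformly in $j$ and $\tau$. Its $H^r$ norm is therefore $O(2^{-j(s+\beta-r)})$. By Taylor's formula
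$$
g_0(h_j^1(x))-g_0(x)=2^{-j}\epsilon\,\big(Dg_0(0)\psi(2^jx)+O(\epsilon+2^{-j})\big),
$$
and the left side vanishes for $|x|\ge2^{-j}$. Consequently
$$
\big\|2^{js}(g_0\circ h_j^1-g_0)-2^{-j\beta}Dg_0(0)\psi_j\big\|=O(2^{-j\alpha}).
$$
Also $D(g_0\circ h_j^1)(0)=Dg_0(0)+O(2^{-j\alpha})$. The norms of $B_jg_0$ and of $(1-\chi_{j,0})\Delta_j\psi_j$ decay faster than any power of $2^{-j}$, and the symbol of $\Delta_j$ is $1$ on $\Sigma_j$. This proves (a).

For (b), let $x_1,x_2,\dots$ run through $P$, visiting each point infinitely often. Use (a) to join $g_{k-1}$ to a smooth $g_k\in\mathcal O_{j_k}(x_k)$ with $j_k>k$. Since this set is open, the later paths can be taken so short that the limit $g$ still lies in it. If the total length is small, $g$ is $C^1$-close to $g_0$ and equal to it on $\partial M$, so it is a volume-preserving diffeomorphism.
\end{proof}

\begin{thm}\label{thm:meagre}
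Let $M$ be a closed three-manifold and let $\mathcal N\subset T_e\D_\mu^s(M)$ be the set of initial velocities of supercritical Euler flows. Then $\mathcal N$ is open and $\exp_e(\mathcal N)$ is meagre in $\D^s_\mu(M)$. More generally, $\exp_e(\mathcal N)\cap\D^r_\mu(M)$ is meagre in $\D^r_\mu(M)$ for every $r$ as in \eqref{r}.
\end{thm}

\begin{proof}
The coefficients of \eqref{index} depend continuously on $(u_0,x)$. Hence $\mathcal N$ is open, and so is the set of points at which a given flow is supercritical. Let $P\subset M$ be countable and dense. Smooth diffeomorphisms are dense in $\D^r_\mu(M)$, cf.\ \cite{EM}. By Proposition \ref{prop:bump}(a), each of the open sets $\bigcup_{j>k}\mathcal O_j(x_0)$, with $x_0\in P$ and $k$ large, is dense. The diffeomorphisms which are rough at all points of $P$ thus form a residual set. By Theorem \ref{thm:rough} this set is disjoint from $\exp_e(\mathcal N)$.
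\end{proof}

In particular, each flow of Example \ref{ex:super} has a whole neighbourhood of initial velocities whose image has empty interior.

\section{Conjugate points and the Fredholm property}

The set $\mathcal N$ has an intrinsic description, which follows from the next result. For smooth geodesics, its ``only if'' part is an $H^s$ version of Preston's theorem \cite{P2} that a singular $\Phi(x,\nu)$ produces an epi-conjugate point in $L^2$.

\begin{thm}\label{thm:fred}
Let $M$ be a closed three-manifold and let $u_0$ lie in the domain of $\exp_e$. Then $d\exp_e(u_0)$ is a Fredholm operator in $H^s$ if and only if the flow is subcritical. In that case its index is zero.
\end{thm}

\begin{proof}
Suppose that the flow is subcritical, and let $\|v\|_{H^s}=1$. By Lemma \ref{lem:planes}(a), $\Phi^{-1}$ is bounded on $\overline U_2\times S^2$. Proposition \ref{prop:freq} gives $|b_{j,x}|\le C(|w_{j,x}(1)|+R_{j,x})$. Summing the squared norms over $x\in X_j$, we get
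$$
2^{j\sigma}\|\Delta_j\tilde\Omega_v\|_{L^2(U_1)}\le C2^{js}\|\Delta_j\tilde J(1)\|+C\varepsilon_j .
$$
For $\chi_1\in C_c^\infty(U_1)$, Lemma \ref{lem:bony} shows that $\Delta_j(\chi_1\Omega_v)-\chi_1\Delta_j\tilde\Omega_v$ has norm $O(2^{-j(\sigma+\alpha)})$. We sum over $j>j_0$ and over a finite partition of unity, and use the estimate $\|v\|_{H^s}\le C(\|dv^\flat\|_{H^\sigma}+\|v\|)$ for divergence-free fields. The result is
$$
1\le C\|J(1)\|_{H^s}+C\Big(\sum_{j>j_0}\varepsilon_j^2\Big)^{1/2}+C_{j_0}\|v\| .
$$
For large $j_0$ the middle term is less than $1/2$. By homogeneity,
$$
\|v\|_{H^s}\le C\|d\exp_e(u_0)v\|_{H^s}+C\|v\|\qquad\text{for all }v,
$$
so $d\exp_e(u_0)$ has closed range and finite-dimensional kernel. For $0<T\le1$ the forms \eqref{index} of $Tu_0$ are, after rescaling time, positive multiples of the forms of $u_0$ restricted to functions supported in $[0,T]$. Hence all the operators $d\exp_e(Tu_0)$ are semi-Fredholm. Their index is constant by continuity, and $d\exp_e(0)$ is the identity.

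Now suppose that the flow is not subcritical but $d\exp_e(u_0)$ is Fredholm. By Lemma \ref{lem:planes}(a) we can centre a chart so that $\Phi(0,\nu_0)^T\ell=0$ for some $\nu_0$ and some unit vector $\ell\perp\nu_0$. For small $\delta$ let $\mathcal C_\delta$ be the cone $\{|\nu-\nu_0|<\delta\}$. There is a real divergence-free field $\phi\in C_c^\infty(\R^3)$ with
$$
\|\phi\|_{H^s}\le1,\qquad \|\ell\cdot\hat\phi\|_{L^2(\Sigma_0\cap\mathcal C_\delta)}\ge c_1,
$$
where $c_1>0$ does not depend on $\delta$. To obtain it, take as Fourier transform $\pi_\nu\ell$ times an even bump function supported in $\Sigma_0\cap(\pm\mathcal C_\delta)$, write this field as the curl of a Schwartz field, and cut the latter off.

Let $g=\eta(1)$. Choose a volume chart centred at $g(0)$ in which the Jacobi matrix of $g$ at $0$ is the identity. Put $\phi_j=2^{3j/2}\phi(2^j\cdot)$, let $Y_j$ be the vector field $2^{-js}\phi_j$ in this second chart, and set $f_j=Y_j\circ g\in T_g\D^s_\mu(M)$. For large $j$ the $f_j$ are bounded in $H^s$ independently of $\delta$, and they tend to zero weakly. Since $g$ is $C^1$, we also have $\|2^{js}f_j-A(1,0)\phi_j\|\to0$. The Fredholm property provides vectors $v_j$, bounded in $H^s$ independently of $\delta$, with $d\exp_e(u_0)v_j-f_j\to0$ in $H^s$. Then \eqref{constraint} gives
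$$
\|\widehat{\phi_j}-\Phi(0,\nu)c_j\|_{L^2(\Sigma_j)}\to0,\qquad\|c_j\|_{L^2(\Sigma_j)}\le C .
$$
On $\mathcal C_\delta$ we have $|\ell\cdot\Phi c_j|\le C\delta|c_j|$. Hence $c_1\le C\delta$, which is false for small $\delta$.
\end{proof}

\begin{cor}
Let $M$ be a closed three-manifold. Then $u_0\in\mathcal N$ if and only if $d\exp_e(Tu_0)$ fails to be Fredholm for some $0<T<1$. For a residual set of $g\in\D^s_\mu(M)$, no geodesic from $e$ to $g$ has a non-Fredholm point before its end. Moreover, $d\exp_e$ is not onto at any point of $\mathcal N$.
\end{cor}

\begin{proof}
If a form \eqref{index} takes a negative value, it does so on a function supported in $[0,T]$ for some $T<1$. If all the forms are nonnegative, a function on which one of them vanishes solves \eqref{model}, so it cannot vanish on $[T,1]$ unless it is zero. In that case $Tu_0$ is subcritical for every $T<1$. The first two claims now follow from Theorems \ref{thm:fred} and \ref{thm:meagre}. If $d\exp_e$ were onto at a point of $\mathcal N$, then $\exp_e(\mathcal N)$ would have interior points, contrary to Baire's theorem.
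\end{proof}

\begin{rem}
The restriction to planes in \eqref{index} cannot be dropped. On $\mathbb T^3$ take a compactly supported circular vortex whose angular velocity is nonincreasing in the radius and has a strict maximum $\pi$ on the axis. Add a vertical velocity, independent of $x_3$ and transported by the vortex, with initial gradient $k\ne0$ on the axis. Without the restriction, the form in Remark \ref{rem:action} is nonnegative. It vanishes only on the axis, for $Y=z\sin\pi t$ with $z\in\mathbb C$ horizontal. The corresponding curve $y=\sin\pi t\,\big(e^{-i\pi t}z,\,-t\,k\cdot e^{-i\pi t}z\big)$ lies in no plane through $0$, so the flow is subcritical. For this flow Theorem \ref{thm:fred} differs from the description of the first conjugate point by the unrestricted equation in \cite{P1}. We do not use that description.
\end{rem}

\section{Axisymmetric configurations}

Let $M$ be a smooth compact oriented three-manifold, possibly with boundary. Let $\Gamma$ be a circle group, or a cyclic group of order at least three, of orientation-preserving isometries of $M$. Suppose that it has an \emph{axis} $\mathsf a$, by which we mean a one-dimensional component of the fixed point set that meets the interior of $M$. Then $\Gamma$ rotates the normal planes of $\mathsf a$. Examples are the ball, the solid torus $D^2\times S^1$ and the sphere $S^3$ with their rotations, and $\mathbb T^3$ with the cyclic permutations of the coordinates.

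Let $\mathcal A^s$ be the path component of $e$ in the group of those elements of $\D^s_\mu(M)$ that commute with $\Gamma$. By uniqueness for the Euler equations, a geodesic with $\Gamma$-invariant initial velocity stays in $\mathcal A^s$. So this group has its own exponential map, see \cite{LMP}.

An element $g\in\mathcal A^s$ preserves $\mathsf a$. Along $\mathsf a$ its differential commutes with a rotation of order at least three, so it maps normal planes to normal planes complex linearly. Trivialize the normal bundle over the universal cover of $\mathsf a$ by parallel transport, and lift $g|_{\mathsf a}$ to this cover. The normal differential becomes a nonvanishing complex function. Its continuous argument $\Theta_g$ is determined by $g$ up to an additive constant, which depends on the lift and on the branch. We call $\sup\Theta_g-\inf\Theta_g$ the \emph{twist} of $g$.

\begin{thm}\label{thm:axi}
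For every $s>5/2$ the exponential map of $\mathcal A^s$ is not onto. More precisely, let $r$ satisfy \eqref{r}. Every smooth $g_0\in\mathcal A^s$ with twist greater than $2\pi$ is an $H^r$ limit of diffeomorphisms $g\in\mathcal A^s\cap H^r$ which are not endpoints of $\Gamma$-equivariant Euler flows of class $H^s$.
\end{thm}

\begin{proof}
At an interior point of the axis take normal coordinates with $e_3$ tangent to $\mathsf a$, and make them into a volume chart as in Section \ref{sec:planes}. In this chart $\Gamma$ still acts by rotations about the $x_3$-axis, so the maps $h_j^\tau$ commute with $\Gamma$.

Choose two points $x,x'$ of the cover, lying over interior points of $M$, with $\Theta_{g_0}(x)-\Theta_{g_0}(x')>2\pi$. Proposition \ref{prop:bump}(b) gives $g\in\mathcal A^s$, arbitrarily close to $g_0$ in $H^r$, which is rough at the projections of both points and satisfies the same inequality.

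Suppose that an equivariant Euler flow ends at $g$. Its normal differential has a continuous argument $\Theta(t,\cdot)$ with $\Theta(0,\cdot)=0$, and $\Theta(1,\cdot)-\Theta_g$ is constant. Hence $|\Theta(1,\cdot)|>\pi$ at $x$ or at $x'$. The axis is totally geodesic, so its normal planes are parallel along it. By Lemma \ref{lem:rot} the flow is supercritical at one of the two points, which contradicts Theorem \ref{thm:rough}.

It remains to exhibit one $g_0$. In the chart above, rotate each point $x$ about the $x_3$-axis through an angle $f(|x|)$, where $f$ is smooth, has small support and equals $3\pi$ near $0$. This map lies in $\mathcal A^s$ and has twist $3\pi$.
\end{proof}

\section{A convex container}

Symmetry of the flow was used above only to keep a plane from being tilted and sheared while it turns. A conical point of the boundary imposes a similar constraint on every flow. That the dynamics at a corner can close up into a simpler system is familiar from the work of Elgindi and Jeong \cite{EJ}. An obstruction at a forced fixed point was used by Lempert and Vivas \cite{LV} for geodesics in the space of K\"ahler metrics.

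Let $K\subset\R^3$ be a convex body of revolution about the $x_3$-axis. Assume that $\partial K$ is smooth except at the two tips $p_\pm$, and that near each tip $K$ is congruent to the cone
$$
x_1^2+x_2^2\le\kappa^2x_3^2,\quad x_3\ge0,\qquad\text{where } 0<\kappa\le1/40 .
$$

\begin{thm}\label{thm:cone}
Let $s>5/2$ and let $r$ satisfy \eqref{r}. There is a volume-preserving diffeomorphism $g$ of $K$, joined to the identity by a path of finite $H^r$-length in $\D^r_\mu(K)$, which is not the endpoint of any Euler flow in $K$ of class $H^s$.
\end{thm}

\begin{proof}
Let $g_0$ rotate each horizontal section of $K$ through an angle $f(x_3)$, where $f$ is smooth, $f=0$ near $p_-$ and $f=2\pi$ near $p_+$. The angles $\tau f$ join $g_0$ to $e$. Apply Proposition \ref{prop:bump}(b) with a set $P$ dense in $K$. The resulting $g$ equals $g_0$ on $\partial K$ and satisfies $Dg(p_\pm)=\mathrm{Id}$.

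Suppose that an Euler flow $\eta$ ends at $g$. We show that it is supercritical at a tip. The matrices $\Lambda$ and $\Omega$ are continuous up to the boundary, so the flow is then supercritical at a point of $P$, contrary to Theorem \ref{thm:rough}.

\smallskip
\emph{The loops at the tips.} The tips are the only points where the tangent cone of $K$ contains no half-space. They are therefore fixed by $\eta(t)$, and each of the curves $D\eta(t,p_\pm)$ is a loop of matrices based at $\mathrm{Id}$. These loops are not both constant. To see this, take a meridian of $\partial K$ from $p_-$ to $p_+$ and consider the polar angle along its image under $\eta(t)$. The angle extends continuously to the two ends, where it is determined by $D\eta(t,p_\pm)$, and its total increment is continuous in $t$. If both loops were constant, the increment would stay in $2\pi\mathbb Z$ and so be constant. But it is $0$ for $t=0$ and $2\pi$ for $t=1$. Let $A(t)$ be a nonconstant one of the two loops.

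\smallskip
\emph{The equation at a tip.} Put $Q=\operatorname{diag}(1,1,-\kappa^2)$ and write $[m]y=m\times y$. Since $A$ preserves the cone and $\det A=1$, we have $A^TQA=Q$. Hence $G=\dot AA^{-1}$ has the form $Q^{-1}[m]$ with $m=m(t)\in\R^3$, and
$$
G-G^T=Q^{-1}[m]+[m]Q^{-1}=\big[\operatorname{diag}(1-\kappa^{-2},1-\kappa^{-2},2)\,m\big].
$$
By continuity \eqref{cauchy} holds at the tip. With $\Omega=[\omega]$ it reads $G-G^T=[q]$, where $q(t)=A(t)\omega$. Solving for $m$, we find
$$
G=a\,Q^{-1}[q]+(\tfrac12-a)\,q_3\,[e_3],\qquad a=-\frac{\kappa^2}{1-\kappa^2}.
$$
Thus $\dot q=Gq=(\frac12-a)q_3\,e_3\times q$. It follows that $q_3=\omega_3$, that $q$ precesses about $e_3$ at the rate $\gamma=(\frac12-a)\omega_3$, and that
$$
A(t)=e^{t\gamma[e_3]}e^{tX},\qquad X=aQ^{-1}[\omega].
$$
In particular $\omega\ne0$. Let $\omega_h$ be the horizontal part of $\omega$. We claim that
\begin{equation}\label{tip}
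|\omega_3|\ge4\pi,\qquad|\omega_h|\le\kappa|\omega_3| .
\end{equation}
If $\omega_h=0$, then $A(t)=e^{t\omega_3[e_3]/2}$ and \eqref{tip} follows from $A(1)=\mathrm{Id}$. If $\omega_h\ne0$, then $e^X=e^{-\gamma[e_3]}$ is a rotation about $e_3$ which fixes $\omega$, so $e^X=\mathrm{Id}$. Since $X\neq0$, its eigenvalues are $0$ and $\pm2\pi ik$ with an integer $k\ge1$. Therefore
$$
4\pi^2k^2=-\tfrac12\operatorname{tr}X^2=a^2\big(\omega_3^2-\kappa^{-2}|\omega_h|^2\big),
$$
and \eqref{tip} follows because $|a|\le1/2$.

\smallskip
\emph{A negative direction.} By \eqref{tip}, the operator norm of $X$ is at most
$$
|a|\big(|\omega_3|+\kappa^{-2}|\omega_h|\big)\le\frac{\kappa}{1-\kappa}\,|\omega_3|\le\frac{|\omega_3|}{39}.
$$
Put $T=4\pi/|\omega_3|\le1$. For $t\le T$ the matrix $\Lambda=e^{tX^T}e^{tX}$ has norm at most $e^{8\pi/39}<2$. Identify the horizontal plane with $\mathbb C$, and take $y=e^{-i\omega_3t/2}-1$ for $t\le T$ and $y=0$ afterwards. Then
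$$
\int_0^1|\dot y|^2dt=\pi|\omega_3|,\qquad\int_0^1\langle\Omega y,\dot y\rangle\,dt=-2\pi|\omega_3| .
$$
So the form \eqref{index} with $\nu=e_3$ is negative on $y$, as required.
\end{proof}

\begin{rem}
At the boundary the proof uses only that $\eta\in C^1([0,1];C^1(K))$. The $H^s$ regularity of the flow is needed only locally in the interior, and this is where the contradiction arises. We have neither used nor developed a theory of the Cauchy problem in $K$. In the setting of Theorem \ref{thm:axi} that theory is supplied by \cite{EM}, and the exponential map does cover a neighbourhood of the identity.
\end{rem}

\end{document}
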